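\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\swapnumbers
\newtheorem{theo}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemm}[subsection]{Lemma}
\newtheorem{coro}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[subsection]{Definition}

\newcommand{\D}{\mathbf D}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\hr}[1]{\mathscr H(#1)}
\newcommand{\gs}{\mathfrak s}
\newcommand{\II}{\mathscr I}
\newcommand{\JJ}{\mathscr J}
\newcommand{\EE}{\mathscr E}
\newcommand{\UU}{\mathscr U}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\hoc}{hocolim}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\conv}{conv}
\renewcommand{\phi}{\varphi}

\title{Finiteness of homotopy types in families of Berkovich spaces}
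\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y\to X$ be an arbitrary morphism between compact Berkovich spaces over a
non-Archimedean field of any characteristic. We prove that its fibers and their
ground field extensions have only finitely many shapes, each that of a finite
simplicial complex. The same holds for homotopy types if the spaces are good (for
instance affinoid), if the morphism is proper, or if the fields involved have a
countable dense subfield. Hrushovski and Loeser had obtained such a theorem for
quasi-projective algebraic families.

We first retract a polydisc onto a skeleton attached to a tower of Weierstrass
polynomials. We then show that the wild ramification of this skeleton is governed by
a bounded number of convex sets, which bounds the homotopy type although we have no
bound on the number of cells. We end with a counter-example: in positive
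characteristic, the homotopy type of the fiber need not be a subanalytic function on
the target.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

\subsection{Motivation}
Let $\phi\colon Y\to X$ be a morphism of Berkovich spaces. In his memoir
\cite{Duc18}, Ducros asks how the fiber $Y_x$ varies with $x$. He distinguishes
problems \emph{on the source}, about local properties of the fibers, from problems
\emph{on the target}, about global ones. The former receive answers close to those of
scheme theory. The latter are treated for proper maps and for images of flat maps,
and are otherwise left aside, because even the set of points with non-empty fiber is
merely subanalytic in the sense of Lipshitz and Robinson \cite{LR}. Images have since
been described through flattening \cite{Duc21,FF}. This text deals, for an arbitrary
morphism, with the global invariant that is specific to Berkovich's theory: the
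homotopy type of $Y_x$.

\subsection{Our results}
We fix a complete non-Archimedean field $k$, of any characteristic and possibly
trivially valued. We call $\phi$ \emph{good} if the pre-image of every affinoid
domain of $X$ is a good space. This holds if $X$ and $Y$ are good, and also if $\phi$
is proper. A \emph{polyhedron} is a space homeomorphic to a finite simplicial
complex. The notion of shape is recalled in \ref{ss-top}.

\begin{theo}\label{main}
Let $\phi\colon Y\to X$ be a morphism between compact $k$-analytic spaces. There is a
finite set $\mathscr F$ of polyhedra such that the following hold for every $x\in X$
and every analytic extension $L$ of $\hr x$.
\begin{enumerate}
\item The space $Y_x\times_{\hr x}L$ has the shape of an element of $\mathscr F$.
\item If $\phi$ is good, or if $L$ has a countable dense subfield, then
$Y_x\times_{\hr x}L$ is homotopy equivalent to an element of $\mathscr F$.
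\end{enumerate}
\end{theo}

No flatness, smoothness, properness or strictness is assumed. By (1), the fibers have
finitely many integral \v Cech cohomology rings, so their Betti numbers are bounded.
If $k$ has a countable dense subfield (as $\mathbf Q_p$, $\mathbf C_p$ and
$\mathbf F_p(\!(t)\!)$ do), then (2) applies to all fibers and all geometric fibers
of every $\phi$. For a non-good morphism and a large field $L$, we only obtain the
shape. Here is a particular case of the theorem.

\begin{coro}\label{laurent}
Let $f_1,\dots,f_a,g_1,\dots,g_b$ be functions on a $k$-affinoid space. The domains
defined by the inequalities $|f_j|\leq r_j$ and $|g_l|\geq s_l$ have finitely many
homotopy types as $(r,s)$ runs through $\R_{>0}^{a+b}$.
\end{coro}

Theorem \ref{main} comes from a statement which does not depend on the ground field:
the homotopy type of a Zariski-closed subset of a polydisc belongs to a finite list
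determined by the degrees of some explicit Weierstrass data (Theorem \ref{bounded}).

\subsection{About our proofs}
One would like to cut $X$ into finitely many subanalytic pieces over which the
topology of the fibers is constant. This is impossible in positive characteristic,
even for the number of connected components (Proposition \ref{counter}). We do not
decide whether it is possible in characteristic zero. The obstacle is wild
ramification, and we use two properties of \'etale covers whose group is a
$p$-group.

First, such a cover of a disc, if connected, has a single boundary point. This lets
us retract the polydisc, compatibly with given functions, onto the pre-image
$\Upsilon$ of the standard skeleton $[0,1]^n$ under an explicit finite map (Section
\ref{s-ret}). The space $\Upsilon$ is a polyhedron (Section \ref{s-poly}), but the
proof gives no uniform bound on its number of cells.

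Second, such a cover of a polyannulus splits over a \emph{convex} part of the
skeleton. It follows that the sheets of $\Upsilon$ are separated by a bounded number
of piecewise convex open sets (Section \ref{s-conv}). However complicated these sets
are, they can be replaced with simple ones without changing the homotopy type
(Section \ref{s-fin}). Uniform Weierstrass preparation then yields the theorem
(Section \ref{s-main}).

\subsection{About previous results}
Hrushovski and Loeser proved the finiteness of homotopy types for quasi-projective
\emph{algebraic} families \cite[Thm.~14.3.1]{HL}, using definability in algebraically
closed valued fields. For analytic spaces, Berkovich proved local contractibility in
the smooth case \cite{Ber99}. The results on analytic families closest to ours
concern connected components. Abbes and Saito \cite[Thm.~5.1]{AS}, then Poineau
\cite{Poi08,Poi14}, described their variation in one-parameter families of domains,
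and Martin \cite{Mar} proved their finiteness for semianalytic sets.

We borrow several ideas. The flow toward the convex hull of a divisor, inflation, and
the lifting of homotopies in the absence of forward branching are taken from
\cite{HL}; flows that increase radii go back to \cite{Ber90}. Towers of iterated
discriminants come from Zariski's equisingularity, see \cite{Mos}. Lemma
\ref{frattini} is of a classical kind, compare \cite[Cor.~3.14]{Wew}. Pre-images of
skeleta of tori are piecewise linear by Ducros \cite{Duc12}; Section \ref{s-poly}
adds the finiteness that we need along the coordinate hyperplanes. Convexity
properties of numerical invariants on polyannuli appear in \cite{KX}. Uniform
Weierstrass theory is due to Lipshitz, Robinson and Cluckers \cite{Lip,LR,CL}.

\section{Background material}

This section fixes our conventions and proves a topological lifting lemma.

\subsection{Conventions in analytic geometry}
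We follow \cite{Ber93} and \cite{Duc18}; compact spaces are Hausdorff. We write
$\D^n$ for the closed unit polydisc, $\D(R)$ for the closed polydisc of polyradius
$R$, and $\eta_r$ for the point $\sum a_I\xi^I\mapsto\max|a_I|r^I$, where some $r_i$
may vanish. Finite flat morphisms are open. An analytic space is the topological
quotient, under the absolute Galois group, of its extension to a completed algebraic
closure. We denote by $p$ the characteristic exponent of the residue field, so a
$p$-group is trivial in residue characteristic zero.

Let $A$ be a normal affinoid algebra which is a domain. Let $E$ be a finite normal
extension of $\Frac A$ with automorphism group $G$, and let $A'$ be the integral
closure of $A$ in $E$. Then $\mathscr M(A')/G\to\mathscr M(A)$ is a homeomorphism.
Above a Zariski-open subset where all inertia groups are trivial,
$\mathscr M(A')\to\mathscr M(A)$ is a universal homeomorphism followed by an \'etale
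$G$-torsor. The first factor has no topological effect, and we shall ignore it.

\subsection{Gauss sections and inflation}\label{ss-infl}
Let $Z$ be an affinoid space and let $0\leq r\leq R$. For $z\in Z$, we denote by
$\gs(z,r)$ the point $\eta_r$ of the fiber of $Z\times\D(R)$ over $z$. The map $\gs$
is a topological embedding. For $w\in Z\times\D(R)$ above $z$, the \emph{inflation}
$\iota(w,r)$ is the point
\[f\longmapsto\max_I|\partial^{[I]}f(w)|\,r^I,\]
where the $\partial^{[I]}$ are the divided derivatives along $\D(R)$. After a field
extension making $w$ rational, it is the Gauss point of the polydisc of center $w$
and polyradius $r$. It is continuous in $(w,r)$, and we have $\iota(w,0)=w$ and
$\iota(w,R)=\gs(z,R)$.

\begin{lemm}\label{proj}
Let $Z$ be an $L$-affinoid space and let $L'=\hr{\eta_R}$, with
$\eta_R\in\D(R)_L$. The maps $Z\times\D(R)\to Z$ and $Z_{L'}\to Z$ are homotopy
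equivalences and have a continuous section.
\end{lemm}

\begin{proof}
The homotopy $(w,t)\mapsto\iota(w,tR)$ retracts $Z\times\D(R)$ onto $\gs(Z,R)$. It
commutes with the projection to $\D(R)$, where it fixes $\eta_R$. Hence it preserves
the fiber $Z_{L'}$ over $\eta_R$, which contains $\gs(Z,R)$.
\end{proof}

\subsection{Width}\label{ss-width}
Let $g=\sum a_I\xi^I$ be a non-zero element of a Tate algebra. We write
$|g|_r=|g(\eta_r)|$, and we say that $I$ is \emph{dominant} at $r\in(0,1]^n$ if
$|a_I|r^I=|g|_r$. The support of $g$ has finitely many minimal elements for the
product order. If $c$ is the least absolute value of their coefficients, every
dominant $I$ satisfies $|a_I|\geq c$. So only finitely many exponents are ever
dominant, and $r\mapsto|g|_r$ is semi-algebraic. The \emph{width} of $g$ is the
largest total degree of these exponents.

\subsection{Conventions in topology}\label{ss-top}
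A map $Z\to Z'$ of compact spaces is a \emph{shape equivalence} if it induces a
bijection $[Z',\Sigma]\to[Z,\Sigma]$ on homotopy classes for every polyhedron
$\Sigma$. A compact space has the shape of a polyhedron if it admits a shape
equivalence to it. The functor $[-,\Sigma]$ turns cofiltered limits of compact spaces
into colimits \cite[Ch.~X]{ES}. A shape equivalence between spaces that are homotopy
retracts of polyhedra is a homotopy equivalence, by Yoneda's lemma.

Let $\II$ be a finite ordered set and let $(Z_i)_{i\in\II}$ be an increasing family
of closed subsets of a compact space $Z$. Its homotopy colimit is
\[\hoc Z_i=\bigcup_{i_0<\dots<i_m}[i_0,\dots,i_m]\times Z_{i_0}\subset|\II|\times Z.\]
A compatible family of homotopy equivalences $Z_i\to Z_i'$ induces a homotopy
equivalence of homotopy colimits \cite[Prop.~4G.1]{Hat}.

\subsection{}\label{ss-lift}
Let $\pi\colon S'\to S$ be an open continuous map with finite fibers between compact
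spaces, and let $h\colon S\times[0,1]\to S$ be a homotopy starting at the identity.
Set
\[\Lambda(s,t)=\{(y,\tau)\in S'\times[0,t]\;:\;\pi(y)=h(s,\tau)\}.\]
The map $\Lambda(s,t)\to[0,t]$ is open and closed with finite fibers. Hence
$\Lambda(s,t)$ has finitely many connected components, and each of them surjects onto
$[0,t]$. We call $t$ \emph{simple} for $s$ if each component has exactly one point
above $t$.

\begin{lemm}\label{lift}
\begin{enumerate}
\item The time $0$ is simple. If $t$ is simple and $h(s,\cdot)$ is constant on
$[t,t']$, then $t'$ is simple. An increasing limit of simple times is simple.
\item Assume that every $t$ is simple for every $s$. Let $H(y,t)$ be the point above
$t$ in the component of $(y,0)$ in $\Lambda(\pi(y),t)$. Then $H$ is continuous.
\end{enumerate}
\end{lemm}

\begin{proof}
In (1) only the last assertion needs an argument. Let $t_0$ be the limit. Choose
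disjoint open neighborhoods $O_1,\dots,O_m$ of the points above $h(s,t_0)$, and a
simple time $t<t_0$ such that $\pi^{-1}(h(s,[t,t_0]))\subset\bigcup O_j$. Each
component of $\Lambda(s,t)$ ends in exactly one $O_j$. Thus $\Lambda(s,t_0)$ is a
disjoint union of $m$ closed sets, each with one point above $t_0$.

For (2) we show that the graph of $H$ is closed. Let $(y_\alpha,t_\alpha)\to(y,t)$ be
a net with $H(y_\alpha,t_\alpha)\to z$, and let $C_\alpha$ be the component of
$(y_\alpha,0)$ in $\Lambda(\pi(y_\alpha),t_\alpha)$. The non-empty connected closed
subsets of $S'\times[0,1]$ form a compact space for the Vietoris topology. A cluster
point of $(C_\alpha)$ is a connected subset of $\Lambda(\pi(y),t)$ containing $(y,0)$
and $(z,t)$. Hence $z=H(y,t)$.
\end{proof}

\section{Covers whose group is a $p$-group}

We give here the property of these covers on which everything rests, and a way to
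recognize them.

\begin{lemm}\label{frattini}
Let $A$ be a closed disc, or a closed annulus of positive modulus, over an analytic
field $L$. Let $A'\to A$ be a connected Galois \'etale cover whose group $\Gamma$ is
a $p$-group. Choose one point of $A'$ above each Shilov point of $A$. The stabilizers
of the chosen points generate $\Gamma$.
\end{lemm}

\begin{proof}
If not, they lie in a normal subgroup of index $p>1$. We get a connected cyclic cover
$A_1\to A$ of degree $p$ which is totally split at the Shilov points. It is trivial
over an open neighborhood $U$ of these points in $A$ \cite[Thm.~3.4.1]{Ber93}. The
projective line is the union of two open subsets, namely $A$ minus its Shilov points
and the complement of $A\setminus U$. Gluing $A_1$ with the trivial cover along their
intersection, we extend $A_1$ to a finite \'etale cover of
$\mathbf P^{1,\mathrm{an}}_L$ which is split at infinity. Such a cover is trivial by
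GAGA, a contradiction.
\end{proof}

\begin{defi}
Let $C$ be a connected analytic space over an algebraically closed field $\Omega$. A
function $g$ on $C$ is \emph{steady} if $g=0$, or if there is $c\in\Omega^\times$
such that $|g-c|<|c|$ everywhere on $C$.
\end{defi}

Products of steady functions are steady, and invertible functions on a closed
polydisc are steady.

\begin{lemm}\label{steady}
Let $C$ be as above and non-empty.
\begin{enumerate}
\item Let $g$ be a function and let $Q_0=\sum c_eZ^e\in\Omega[Z]$. If
$|Q_0(g)|<\max|c_e||g|^e$ everywhere, then $g$ is steady.
\item If $C$ is integral, a root of a monic polynomial with steady coefficients is
steady.
\item Let $\gamma$ be an $\Omega$-automorphism of $C$ with $\gamma^\ell=1$ for a
prime $\ell\neq p$, and let $a$ be a function. If $\gamma a-a=tg$, with $t$
invertible and $\gamma$-invariant and $g$ steady, then $g=0$.
\end{enumerate}
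\end{lemm}

\begin{proof}
The inequality in (1) reads $\prod|g-\alpha|<\prod\max(|g|,|\alpha|)$, where $\alpha$
runs through the roots of $Q_0$. So $g$ maps $C$ into the union of the open discs
$\{|Z-\alpha|<|\alpha|\}$. These discs are equal or disjoint, and $C$ is connected.

For (2), let $g\neq0$ be a root. After dividing by a power of $Z$, the constant
coefficient is invertible. We apply (1) to the polynomial obtained by replacing each
coefficient with its constant $c$.

In (3) we have $\sum_{m=0}^{\ell-1}\gamma^mg=0$. If $|g-c|<|c|$ everywhere, the same
holds for each $\gamma^mg$. The sum then has absolute value $|\ell c|=|c|\neq0$.
\end{proof}

\section{Towers and retractions}\label{s-ret}

From now on $K$ is a non-trivially valued analytic field and
$T_i=K\langle y_1,\dots,y_i\rangle$. We attach a skeleton to suitable sequences of
Weierstrass polynomials, and we retract $\D^n$ onto it one variable at a time.

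\begin{defi}
For a monic polynomial $P$ with roots $a_1,\dots,a_d$, set
$\Diff(P)=\prod_{j\neq l}(Z-a_j+a_l)$. A \emph{tower} is a sequence of monic
polynomials $P_i\in T_{i-1}^\circ[y_i]$ of degrees $d_i\geq1$, for $1\leq i\leq n$,
with the following property. For $i\geq2$, every non-zero coefficient of
\[R_i=\Diff\bigl(P_i\cdot(P_i-\xi_i)\bigr)\in T_{i-1}[\xi_i,Z]\]
divides $P_{i-1}$ in $T_{i-1}$. The tower is \emph{adapted} to
$f_1,\dots,f_m\in T_n$ if every $f_j$ divides $P_n$.
\end{defi}

\subsection{Existence}\label{ss-exist}
Non-zero functions $f_1,\dots,f_m$ admit an adapted tower after a change of
coordinates. Indeed, after a substitution $y_l\mapsto y_l+y_n^{e_l}$ for $l<n$,
Weierstrass preparation writes $\prod f_j$ as a unit times a monic polynomial
$\omega$, and we set $P_n=y_n\omega$. We then repeat this in $T_{n-1}$ with the
non-zero coefficients of $R_n$. Weierstrass theory also shows that every divisor of
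$P_i$ in $T_i$ is a unit times a monic divisor of $P_i$ in $T_{i-1}[y_i]$.

\subsection{The skeleton}
Fix a tower. For $0\leq i\leq n$, the morphism
\[\pi_i=(y_1,\dots,y_i,P_{i+1},\dots,P_n)\colon\D^n\to\D^n\]
is finite and flat, by Weierstrass division by the polynomials $P_j-\xi_j$. We set
\[S_i=\gs(\D^i\times[0,1]^{n-i}),\qquad\Upsilon_i=\pi_i^{-1}(S_i).\]
Thus $\Upsilon_n=\D^n$. The \emph{skeleton} of the tower is $\Upsilon=\Upsilon_0$.
The map $\pi=(|P_1|,\dots,|P_n|)$ from $\Upsilon$ to $[0,1]^n\simeq S_0$ is open, with
finite fibers.

\begin{lemm}\label{disc}
Let $s'\in\D^{i-1}$ and let $K_1$ be a completed algebraic closure of $\hr{s'}$. Let
$B$ be a closed disc in the $y_i$-line, with center $\beta\in K_1^\circ$ and radius
in $|K_1^\times|\cap(0,1]$, containing no root of $P_i(s',\cdot)$. Let
$r\in[0,1]^{n-i}$, and let $\Omega$ be a completed algebraic closure of the residue
field of $\eta_r\in\D^{n-i}_{K_1}$. Denote by $\xi_{i+1},\dots,\xi_n\in\Omega$ the
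coordinates of $\eta_r$, and set
\[W=\pi_i^{-1}\bigl(\{s'\}\times B_\Omega\times\{\xi\}\bigr).\]
Each connected component of $W$ has exactly one point above the Gauss point of
$B_\Omega$, and every divisor of $P_n$ has constant absolute value on it.
\end{lemm}

\begin{proof}
A \emph{branch} of level $j\geq i$ is a solution $(y_{i+1},\dots,y_j)$ of the
equations $P_l=\xi_l$ $(i<l\leq j)$ in the integral closure of $\mathscr O(B_\Omega)$
in an algebraic closure of its fraction field. Its coordinates are power-bounded, so
elements of $T_j$ can be evaluated along it. Let $E$ be the field generated by the
roots of the polynomials $P_j(P_j-\xi_j)$ along all branches of level $j-1$, for all
$j>i$. It is a finite normal extension of $\Frac\mathscr O(B_\Omega)$. Let $G$ be its
automorphism group and let $C$ be the normalization of $B_\Omega$ in $E$. We prove
the following by induction on $j$.
\begin{enumerate}
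\item[(a$_j$)] Along a branch of level $j-1$, the differences of the roots of
$P_j(P_j-\xi_j)$ are steady on $C$.
\item[(b$_j$)] Along a branch of level $j$, the divisors of $P_j$ are steady on $C$.
\end{enumerate}
Assertion (b$_i$) holds because the divisors of $P_i$ are invertible on $B_\Omega$.
Assume (b$_{j-1}$). A coefficient of $R_j$, viewed as a polynomial in $Z$, has the
form $\sum\delta_m\xi_j^m$ with each $\delta_m$ steady. The values of the $\delta_m$
at a point above $\beta$ are algebraic over the completion of
$K_1(\xi_{i+1},\dots,\xi_{j-1})$. By the choice of $\xi_j$, we get
$|\sum\delta_m\xi_j^m|=\max|\delta_m\xi_j^m|$ at this point. A sum of steady
functions with this property is steady, and (a$_j$) follows from Lemma
\ref{steady}~(2). A divisor of $P_j$ is a unit of $T_j$ times a product of
differences between $y_j$ and roots of $P_j$, whence (b$_j$).

Let $\gamma\in G$. Assume either that $\gamma$ has prime order $\ell\neq p$, or that
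it fixes a point of $C(\Omega)$. Suppose that it fixes all branches of level $j-1$.
Along such a branch it permutes the roots of $P_j(P_j-\xi_j)$, so $\gamma a-a$ is
steady for each root $a$. This difference is zero: by Lemma \ref{steady}~(3) in the
first case, and because it vanishes at a point in the second. By induction
$\gamma=1$. Thus $G$ is a $p$-group acting without inertia. By Lemma \ref{frattini},
$C$ has one point above the Gauss point.

Each branch of level $n$ defines a morphism $C\to W$. The images cover $W$, because
$W$ is flat over $B_\Omega$. Suppose that two images meet. After applying an element
of $G$ to one of the branches, they agree at a point of $C(\Omega)$, and then they
are equal by the assertions (a$_j$). So these images are the connected components of
$W$, and the lemma follows in view of (b$_n$).
\end{proof}

\begin{theo}\label{retract}
There is a strong deformation retraction of $\D^n$ onto $\Upsilon$ which preserves
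$|P_1|,\dots,|P_n|$ and the absolute value of every divisor of $P_n$.
\end{theo}

\begin{proof}
It suffices to retract $\Upsilon_i$ onto $\Upsilon_{i-1}$ in this way. For
$s\in\D^i$, let
\[\rho(s)=\min_{m\geq1}\bigl|P_i(s)/\partial_{y_i}^{[m]}P_i(s)\bigr|^{1/m}\]
be the distance from $y_i$ to the roots of $P_i$, with $\rho(s)=0$ if $P_i(s)=0$.
This function is continuous; at the zeros of $P_i$ we use the bound
$\rho\leq|P_i|^{1/d_i}$. Set $h(s,t)=\iota(s,\min(t,\rho(s)))$, the inflation being
taken in the variable $y_i$. It retracts $\D^i$ onto the set $\mathsf H_i$ of points
which are, geometrically, Gauss points of $y_i$-discs containing a root of $P_i$
(radius zero is allowed).

Now $\mathsf H_i$ is the pre-image of $\gs(\D^{i-1}\times[0,1])$ under the finite map
$(y_1,\dots,y_{i-1},P_i)$. A Gauss norm extends uniquely to a finite extension of its
complete field of coefficients. Therefore
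\[\Upsilon_{i-1}=\pi_i^{-1}\bigl(\gs(\mathsf H_i\times[0,1]^{n-i})\bigr).\]
We let $h$ act on the first factor of $S_i\simeq\D^i\times[0,1]^{n-i}$, and we lift
it along the open map $\Upsilon_i\to S_i$.

Fix $(s,r)$, let $s'$ be the image of $s$ in $\D^{i-1}$, and use the notation of
Lemma \ref{disc}. Let $t<\rho(s)$ belong to $|K_1^\times|$. We claim that $t$ is
simple and that the divisors of $P_n$ have constant absolute value on each component
of $\Lambda((s,r),t)$. This is clear if $h(s,\cdot)$ is constant on $[0,t]$.
Otherwise $t$ exceeds the radius of a lift of $s$ to $\D^1_{K_1}$. This lift then
lies in a disc $B$ of radius $t$ as in Lemma \ref{disc}.

Put $L=\hr{\gs(s',r)}$, so that $\Omega$ is a completed algebraic closure of $L$. The
path $\tau\mapsto\gs(h(s,\tau),r)$, for $\tau\leq t$, lies in the image $V$ of
$B_\Omega$ in the $y_i$-disc over $L$. It ends at the image of the Gauss point. The
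Galois conjugates of $B_\Omega$ are finite in number and pairwise disjoint, so
$\pi_i^{-1}(V)$ is the Galois quotient of the disjoint union of the conjugates of
$W$. Each of its components is thus the image of a component of $W$, and the claim
follows from Lemma \ref{disc}.

By Lemma \ref{lift}, every time is simple and $h$ lifts to a homotopy $H$ of
$\Upsilon_i$. It fixes $\Upsilon_{i-1}$ and ends in it. It preserves the absolute
values of the divisors of $P_n$, by the claim and by continuity. Finally each $|P_j|$
factors through $\pi_i$ and is preserved by $h$.
\end{proof}

\section{The skeleton is a polyhedron}\label{s-poly}

We set $\Theta=K\langle\xi_1,\dots,\xi_n\rangle$ and $F=\Frac\Theta$. The tower makes
$T_n$ a finite free $\Theta$-algebra through $\xi_i\mapsto P_i$. The purpose of this
section is to triangulate $\Upsilon$; no uniformity is claimed here.

An ultrafilter $\UU$ on $(0,1]^n$ defines a valuation
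$v_\UU\colon f\mapsto(|f|_r)_r$ on $F$, with values in an ultrapower of $\R$. By
\ref{ss-width}, its value group is generated by $|K^\times|$ and the $v_\UU(\xi_i)$.
We denote henselizations by the superscript $h$.

\begin{lemm}\label{stable}
If $K$ is algebraically closed, the valued field $(F,v_\UU)$ is defectless.
\end{lemm}

\begin{proof}
We argue by induction on $n$. Fix $\varpi\in K$ with $0<|\varpi|<1$, and let $\theta$
have the smallest value among $\varpi,\xi_1,\dots,\xi_n$. Its powers tend to zero. If
$\theta=\varpi$, put $F_0=K(\xi)$. If $\theta=\xi_n$, say, put
$F_0=(\Frac K\langle\xi_1,\dots,\xi_{n-1}\rangle)(\xi_n)$. In both cases, truncating
series shows that $F_0$ is dense in $F$. Moreover $F_0$ is obtained from a defectless
field by Gauss extensions, so it is defectless by the generalized stability theorem
\cite[Thm.~1.1]{Kuh}.

By continuity of roots and Krasner's lemma, every finite separable extension of $F^h$
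is a compositum $F^hE_0$ with $E_0$ finite over $F_0^h$. Since $F^h/F_0^h$ is
immediate,
\[[F^hE_0:F^h]\leq[E_0:F_0^h]=ef(E_0/F_0^h)\leq ef(F^hE_0/F^h).\]
Thus separable extensions have no defect. In positive characteristic, the field
$F^{1/p^m}=\Frac K\langle\xi^{1/p^m}\rangle$ has an orthogonal basis of monomials over
$F$, so it has no defect. Its own separable extensions have no defect, by Frobenius.
Every finite extension of $F$ lies in one of them, for some $m$.
\end{proof}

\begin{lemm}\label{count}
Assume that $K$ is algebraically closed, and let $E$ be a finite $F$-algebra. The
number $\nu(r)$ of local factors of $E\otimes_F\hr{\eta_r}$ is a semi-algebraic
function of $r\in(0,1]^n$.
\end{lemm}

\begin{proof}
We may assume that $E$ is \'etale. The Stone space of the algebra of semi-algebraic
sets is compact, so it suffices to show that the limit of $\nu$ along an ultrafilter
$\UU$ depends only on the semi-algebraic members of $\UU$. These members determine
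the valuation ring of $v=v_\UU$.

The ultraproduct $F^*$ of the fields $\hr{\eta_r}$ is henselian, so it contains
$F^h$. The limit of $\nu$ is the number of factors of $E\otimes_FF^*$. We are reduced
to proving that $F^h$ is algebraically closed in $F^*$. By Lemma \ref{stable}, $F^h$
has no proper finite immediate extension. So it is enough to find, for every non-zero
$\alpha=(\alpha_r)\in F^*$ algebraic over $F$, some $f\in F$ with
$v(\alpha-f)<v(\alpha)$.

Let $\widetilde K$ be the graded reduction of $K$ \cite[App.~A]{Duc18}. Its
underlying ring is a domain; let $\kappa$ be the ordinary fraction field of
$\widetilde K[\xi]$. The graded reduction of $\hr{\eta_r}$ is the graded fraction
field of $\widetilde K[\xi]$, with $\xi_i$ of degree $r_i$. Every
$a\in\hr{\eta_r}^\times$ thus has a reduction $\mathrm{in}_r(a)\in\kappa^\times$. For
$a\in\Theta$, it takes finitely many values as $r$ varies.

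Take an equation of $\alpha$ over $\Theta$ and keep its terms of largest absolute
value. We see that for almost all $r$, the element $\mathrm{in}_r(\alpha_r)$ is a
root of a fixed non-zero polynomial over $\kappa$. It is therefore almost always
equal to a fixed fraction $g/g'$, with $g,g'\in\widetilde K[\xi]$. The homogeneous
components $g_0$ and $g_0'$ of highest degree are the same for almost all $r$. We
have $g/g'=g_0/g_0'$ because this fraction is homogeneous. We take for $f$ the
quotient of termwise lifts of $g_0$ and $g_0'$ to $K[\xi]$.
\end{proof}

\begin{prop}\label{semialg}
The skeleton $\Upsilon$ is homeomorphic to a compact semi-algebraic set on which
$|f|$ is semi-algebraic for every $f\in T_n$.
\end{prop}

\begin{proof}
Assume first that $K$ is algebraically closed. We apply Lemma \ref{count} to every
face of $[0,1]^n$ defined by the vanishing of some coordinates. We obtain a
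semi-algebraic triangulation of the cube such that the cardinality of the fibers of
$\pi$ is constant on each open simplex. As $\pi$ is open and proper, it is a covering
over each open simplex, hence a trivial one. For general $K$, the Galois group
permutes the sheets of these coverings, so the same conclusion holds.

A section over an open simplex extends continuously to the closed simplex, since its
cluster set at a boundary point is connected and finite. Therefore $\Upsilon$ is a
finite union of closed simplices glued along faces, and $\pi$ is simplicial after
barycentric subdivision. The function $|f|$ is continuous, and its value at
$y$ is one of the finitely many numbers read off the Newton polygon at $\pi(y)$ of
the characteristic polynomial of $f$ over $\Theta$. These numbers are semi-algebraic
functions of $\pi(y)$, so $|f|$ is semi-algebraic.
\end{proof}

\begin{coro}\label{anr}
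An affinoid space over a field with a countable dense subfield is a compact
metrizable absolute neighborhood retract.
\end{coro}

\begin{proof}
By Lemma \ref{proj}, the space is a retract of a strictly affinoid space
$Z\subset\D^n$ over a non-trivially valued field with the same property. The space
$Z$ is metrizable, and finite-dimensional by \cite[Thm.~3.2.6]{Ber90}. Let $z\in Z$,
and let $O$ be an open neighborhood of $z$ defined by conditions on finitely many
functions $|g_j|$. Choose a tower adapted to the $g_j$ and to equations of $Z$. Then
$O$ deformation retracts onto the semi-algebraic set $O\cap\Upsilon$. The pre-image
of a contractible neighborhood of the image of $z$ can be contracted inside $O$. So
$Z$ is locally contractible, and we conclude by \cite[Ch.~V, \S10]{Bor}.
\end{proof}

\section{Convexity of the splitting loci}\label{s-conv}

We now describe the sheets of $\Upsilon$ by a bounded number of convex sets.
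Convexity in $\R_{>0}^n$ always refers to logarithmic coordinates. If $S$ is a space
over $\Delta$ and $C\subset\Delta$, we write $S|_C$ for the pre-image of $C$.

\subsection{Generic translates}\label{ss-trans}
Let $r_0\in\R_{>0}^n$ and let $u$ be an integral $n\times m$ matrix. Put
$L=\hr{\eta_{r_0}}$, and let $\alpha\in L^n$ be the coordinates of $\eta_{r_0}$.
Consider the morphism $j\colon t\mapsto\alpha t^u$ from the $m$-dimensional torus over
$L$ to the $n$-dimensional torus.

The substitution $(\alpha,t)\mapsto(\alpha t^u,t)$ is an invertible monomial change
of variables. Hence $j(\eta_\rho)=\eta_r$ with $r=r_0\rho^u$, and $\hr{\eta_\rho}$ is
the completion of $\hr{\eta_r}(t)$ for a Gauss norm. Its tensor product with a finite
extension of $\hr{\eta_r}$ is a field. Consequently, \emph{pulling back a finite
morphism by $j$ does not change its fiber over $\eta_r$ as a set}.

\subsection{Spaces of sections}
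Let a finite group $G$ act on a Hausdorff space $S$, and let $H$ be a subgroup. We
set
\[\EE_H(S)=\{v\in S\;:\;G_v\subset H\}/H,\]
where $G_v$ is the stabilizer. Every $v$ has a $G_v$-stable open neighborhood which
is disjoint from its other translates. So $\EE_H(S)\to S/G$ is a local homeomorphism.
When $S/G$ is an open convex set $C$, we say that $\EE_H(S)$ is \emph{convex} if it
has at most $[G:H]$ connected components, each mapping homeomorphically onto an open
convex subset of $C$.

\begin{lemm}\label{pconvex}
Let $C\subset\R_{>0}^m$ be open and convex, and let $A=\{|t|\in C\}$ be the
corresponding polyannulus over an analytic field. Let $S$ be the pre-image of
$\{\eta_\rho\}_{\rho\in C}$ in an \'etale torsor over $A$ under a $p$-group $\Gamma$.
Then $\EE_H(S)$ is convex for every subgroup $H$ of $\Gamma$.
\end{lemm}

\begin{proof}
The $\Gamma$-space $S$ has the following property.
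\begin{enumerate}
\item[$(*)$] Let $I\subset C$ be a segment of rational direction. Let $v_0,v,v_1$ lie
in the same component of $S|_I$, with $v_0$ and $v_1$ above the two ends. Then
$\Gamma_v\subset\langle\Gamma_{v_0},\Gamma_{v_1}\rangle$.
\end{enumerate}
Indeed, by \ref{ss-trans} the space $S|_I$ is the pre-image of the skeleton in a
$\Gamma$-torsor over a closed annulus. We apply Lemma \ref{frattini} to the component
of this torsor that contains our three points.

We now prove the conclusion for every $\Gamma$-space with open convex quotient $C$
satisfying $(*)$, by induction on $|\Gamma|$. It is clear if $H=\Gamma$. Otherwise
choose a normal subgroup $\Gamma'\supset H$ of index $p$. Let $C'\subset C$ be the
open set above which the stabilizers lie in $\Gamma'$. Every component of $S|_I$
surjects onto $I$, so by $(*)$ the set $C'$ contains every segment of rational
direction with ends in $C'$. Being open, it is convex.

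The map $S|_{C'}/\Gamma'\to C'$ is a covering of degree $p$, hence is trivial. So
$S|_{C'}$ is a disjoint union of $p$ spaces $S_a$, each with an action of $\Gamma'$
that has quotient $C'$ and satisfies $(*)$. Since $\EE_H(S)=\coprod_a\EE_H(S_a)$, the
induction hypothesis concludes the proof.
\end{proof}

\begin{defi}
Consider a tower adapted to $f_1,\dots,f_m$. Let $\chi\in\Theta[Z]$ be the product of
$Z$ and the characteristic polynomials over $\Theta$ of
$y_1,\dots,y_n,f_1,\dots,f_m$. Set
\[Q=\Diff(\chi)=\sum q_eZ^e\in\Theta[Z].\]
The tower has \emph{complexity} at most $N$ if $n$, $m$, the degrees $d_i$ and the
widths of the non-zero $q_e$ are at most $N$.
\end{defi}

\subsection{The cells}\label{ss-cells}
Fix such a tower and a real number $\eps\in(0,1)$. Put
$\Delta=\prod_i[\eps^{d_i},1]$. Consider the functions
$\mu_{e,I}(r)=|a_{e,I}|r^I$, where $a_{e,I}\xi^I$ is a non-zero term of $q_e$ of
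degree at most $N$. Consider also the functions
$(\mu_{e,I}/\mu_{e',I'})^{1/(e'-e)}$ for $e\neq e'$, together with the constant
$\eps$. We cut $\Delta$ by its facets and by all hyperplanes along which two
functions of the first kind, or two of the second kind, agree.

We get a number of relatively open convex \emph{cells} which is bounded in terms of
$N$. Their directions are rational. On a cell, the dominant exponents of each $q_e$
and the combinatorial type of the Newton polygon of $Q$ are constant. The distinct
absolute values of the non-zero roots of $Q$ are monomial functions on the cell. They
never coincide, and their position with respect to $\eps$ is constant.

Let $E$ be a normal closure of $\Frac T_n$ over $F$, with automorphism group $G$, and
let $G_1$ be the subgroup fixing $T_n$. The order of $G$ is bounded in terms of $N$.
Let $\widehat\D$ be the normalization of $\mathscr M(\Theta)$ in $E$, and let
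$\widehat\Upsilon$ be the pre-image of $\{\eta_r\}_{r\in\Delta}$. Then
$\widehat\Upsilon/G=\Delta$ and $\widehat\Upsilon/G_1=\Upsilon|_\Delta$.

\begin{prop}\label{convex}
For every cell $\sigma$ and every subgroup $H$ of $G$, the space
$\EE_H(\widehat\Upsilon|_\sigma)$ is convex.
\end{prop}

\begin{proof}
Choose $r_0\in\sigma$. Let $u$ be an integral matrix whose columns form a basis of
the direction of $\sigma$ and whose entries are divisible by $M=(\deg Q)!$. With the
notation of \ref{ss-trans}, let $A$ be the polyannulus $\{r_0|t|^u\in\sigma\}$ over
$L$. We identify its skeleton with $\sigma$. Let $\Omega$ be a completed algebraic
closure of $L$, let $A'$ be the pull-back of $\widehat\D$ to $A_\Omega$, and let $S'$
be the part of $A'$ above the skeleton. By \ref{ss-trans}, $\widehat\Upsilon|_\sigma$
is the quotient of $S'$ by the absolute Galois group of $L$.

\emph{The monodromy of $A'$ is a $p$-group.} The dominant terms of a non-zero $q_e$
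pull back to multiples of a single monomial in $t$, and their sum has no cancellation
at $\alpha$. Hence
\[q_e\circ j=c_et^{I_e}(1+\epsilon_e),\]
where $c_e\in L^\times$, where $M$ divides $I_e$, and where $|\epsilon_e|<1$
everywhere on $A$. In particular, the non-zero roots of $Q$ are invertible on $A'$.
As $G$ acts faithfully on the roots of $\chi$, it has no inertia above $j(A)$. So
$A'\to A_\Omega$ is a $G$-torsor.

Let $A^0$ be a component of $A'$, with stabilizer $\Gamma$, and let $g$ be a non-zero
root of $Q$. By continuity, $|g|$ is given on all of $A^0$ by a single edge of the
Newton polygon. The indices $e$ on this edge satisfy $I_e+eI=\mathrm{constant}$ for
some vector $I$, which is integral because $M$ divides the $I_e$. Lemma
\ref{steady}~(1), applied to the sum of the $c_eZ^e$ over this edge, shows that
$t^{-I}g$ is steady on $A^0$. If $\gamma\in\Gamma$ had prime order $\ell\neq p$, it
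would move some root $a$ of $\chi$, and $g=\gamma a-a$ would contradict Lemma
\ref{steady}~(3). So $\Gamma$ is a $p$-group.

\emph{Convexity over $\Omega$.} Put $S^0=S'\cap A^0$. Then $S'=G\times_\Gamma S^0$,
and
\[\EE_H(S')=\coprod_{\gamma\in H\backslash G/\Gamma}
\EE_{\Gamma\cap\gamma^{-1}H\gamma}(S^0).\]
The indices $[\Gamma:\Gamma\cap\gamma^{-1}H\gamma]$ add up to $[G:H]$. By Lemma
\ref{pconvex}, $\EE_H(S')$ is convex.

\emph{Descent.} The Galois action commutes with $G$, which is transitive on the
fibers of $S'\to\sigma$. Let $v'\in S'$ have image $v\in\widehat\Upsilon$. Then $G_v$
consists of the elements that send $v'$ into its Galois orbit. So $G_v\subset H$ if
and only if $G_{v'}\subset H$ and the Galois orbit of $v'$ lies in $Hv'$. In other
words, $\EE_H(\widehat\Upsilon|_\sigma)$ is the fixed locus of the Galois group in
$\EE_H(S')$. Each component of $\EE_H(S')$ injects into $\sigma$, so this fixed locus
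is a union of components.
\end{proof}

\begin{defi}\label{atlas}
Let $\Delta$ be a compact convex polytope, cut into cells by a finite arrangement of
hyperplanes which includes its facets. Let $\pi\colon S\to\Delta$ be an open
continuous map with $S$ compact. A \emph{convex atlas} is a finite family of charts
$(U_c,V_c)_{c\in\mathscr C}$ such that:
\begin{itemize}
\item $U_c$ is open in $\Delta$, and $U_c\cap\sigma$ is convex for every cell
$\sigma$;
\item $V_c$ is open and closed in $S|_{U_c}$;
\item given two distinct points of a fiber of $\pi$, some $V_c$ contains exactly one
of them.
\end{itemize}
A closed subset $S'$ of $S$ is \emph{cellular} if $S'|_\sigma$ is open in
$S|_\sigma$ for every cell $\sigma$.
\end{defi}

\begin{theo}\label{charts}
In the situation of \ref{ss-cells}, the map $\Upsilon|_\Delta\to\Delta$ has a convex
atlas whose cardinality is bounded in terms of $N$. The subsets $\{|f_j|\leq\eps\}$
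of $\Upsilon|_\Delta$ are cellular.
\end{theo}

\begin{proof}
The last assertion follows from \ref{ss-cells}, since $f_j=f_j-0$ is a non-zero root
of $Q$.

Fix a subgroup $H$ and write $\EE=\EE_H(\widehat\Upsilon)$. Let $c$ be a component of
$\EE|_\sigma$, and let $\sigma'$ be a cell whose closure contains $\sigma$. A point
of $c$ has a neighborhood in $\EE$ which maps homeomorphically onto a small ball of
$\Delta$, and this ball meets $\sigma'$ in a non-empty convex set. So the point lies
in the closure of exactly one component $c(\sigma')$ of $\EE|_{\sigma'}$. This
component depends locally constantly on the point, hence depends only on $c$.

The union $O_c$ of the $c(\sigma')$ is open in $\EE$, because
$c(\sigma')(\sigma'')=c(\sigma'')$. By Proposition \ref{convex}, it maps
homeomorphically onto an open subset $U_c$ of $\Delta$ which meets every cell in a
convex set. Let $\widehat V_c$ be the pre-image of $O_c$ in $\widehat\Upsilon$. Its
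translates under $G/H$ form an open partition of $\widehat\Upsilon|_{U_c}$. So its
image $V_c$ in $\Upsilon|_{U_c}$ is open and closed.

Letting $H$, $\sigma$ and $c$ vary, we get a bounded number of charts. Given
$v\in\widehat\Upsilon$, take $H=G_v$ and the component $c$ that contains the class of
$v$. Then $\widehat V_c$ meets the fiber of $v$ only in $v$. Hence the charts
separate the points of the fibers.
\end{proof}

\section{A finiteness theorem for convex atlases}\label{s-fin}

This section is purely topological. The open sets $U_c$ may be arbitrarily
complicated. We shrink them to simple sets with the same pattern of intersections.

\begin{theo}\label{finite}
For every integer $N$ there is a finite set of polyhedra with the following property.
Let $S\to\Delta$ have a convex atlas, and let $(S_i)_{i\in\II}$ be an increasing
family of cellular subsets, each of which is a polyhedron. Assume that the dimension
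of the ambient space of $\Delta$, the number of hyperplanes, the number of charts and
the cardinality of $\II$ are at most $N$. Then $\hoc S_i$ is homotopy equivalent to
an element of this set.
\end{theo}

\begin{proof}
\emph{Step 1: quotients of $S$.} For $J\subset\mathscr C$, put
$U_J=\bigcap_{c\in J}U_c$. A point of $S|_{U_J}$ has a \emph{pattern}
$(1_{V_c})_{c\in J}\in\{0,1\}^J$. The points of $S_i|_{U_J\cap\sigma}$ with a given
pattern form an open and closed subset of $S|_{U_J\cap\sigma}$. Its image is open and
closed in the convex set $U_J\cap\sigma$. Therefore the set $\mathscr P_i(J,\sigma)$
of patterns occurring in $S_i$ above $r\in U_J\cap\sigma$ does not depend on $r$.

Let $\mathbf W=(W_c)$ be a family of open subsets $W_c\subset U_c$. Put
$\delta_c(r)=\min(1,\mathrm{dist}(r,\Delta\setminus W_c))$ and
$J_{\mathbf W}(r)=\{c:r\in W_c\}$. Let $M_i(\mathbf W)$ be the image of $S_i$ under
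the continuous map
\[v\longmapsto\bigl(\pi(v),(\delta_c(\pi(v))1_{V_c}(v))_c\bigr)
\in\Delta\times\R^{\mathscr C}.\]
With patterns extended by zero, we have
\begin{equation}\label{model}
M_i(\mathbf W)=\bigcup_\sigma\bigl\{(r,(\delta_c(r)e_c)_c)\;:\;r\in\sigma,\
e\in\mathscr P_i(J_{\mathbf W}(r),\sigma)\bigr\}.
\end{equation}

Let $\mathbf W'$ be another such family. Let $\Psi\colon\Delta\to\Delta$ be a
continuous map which sends each cell into itself and satisfies
$\Psi^{-1}(W_c')\subset W_c$ for all $c$. By \eqref{model}, the formula
\[(r,(\delta_c(r)e_c)_c)\longmapsto(\Psi(r),(\delta_c'(\Psi(r))e_c)_c)\]
defines a map $\Psi_*\colon M_i(\mathbf W)\to M_i(\mathbf W')$. It is continuous,
because its composite with the quotient map from $S_i$ is continuous. This
construction is compatible with composition, and with homotopies through maps
satisfying the same conditions.

\emph{Step 2: hulls.} For $O\subset\Delta$, set
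$\hull(O)=\bigcup_\sigma\conv(O\cap\overline\sigma)$. Two closed cells meet along a
common face, so $\hull(O)\cap\overline\sigma=\conv(O\cap\overline\sigma)$.

The hull of an open set is open. Indeed, let $z=\sum t_az_a$ with
$z_a\in O\cap\overline\sigma$. For $\tau>0$, the set $(1-\tau)z+\tau\overline\sigma$
is a neighborhood of $z$ in the polytope $\overline\sigma$. Its points have the form
$\sum t_a((1-\tau)z_a+\tau z')$, so they lie in the hull when $\tau$ is small.

We also have $\hull(U_c)=U_c$. Indeed, the open segment between two points of
$U_c\cap\overline\sigma$ lies in a single cell, and it meets $U_c$ near both ends.

Whenever $U_J\cap\sigma\neq\emptyset$ (the set $J$ may be empty), choose a point
$w_{J,\sigma}$ in it, and an open ball of $\Delta$ centered there whose closure lies
in $U_J$. Let $A_c$ be the hull of the points $w_{J,\sigma}$ with $c\in J$, and let
$U_c'$ be the hull of the union of the corresponding balls. Then $A_c$ is compact,
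$U_c'$ is open, and $A_c\subset U_c'\subset\overline{U_c'}\subset U_c$.

Call $\mathbf W$ \emph{admissible} if
$U_c'\subset W_c=\hull(W_c)$ and $\overline{W_c}\subset U_c$ for all $c$. Admissible
families form a directed set, and they exhaust the $U_c$. The charts separate the
points of the fibers, so
\begin{equation}\label{limit}
S_i=\varprojlim_{\mathbf W}M_i(\mathbf W).
\end{equation}

\emph{Step 3: if $\mathbf W$ is admissible, the map
$\mathrm{id}_*\colon M_i(\mathbf W)\to M_i(\mathbf U')$ is a homotopy equivalence.}
For $r\in\Delta$, let $\sigma(r)$ be its cell and put $J(r)=\{c:r\in U_c\}$. Choose a
neighborhood of $r$ which meets only cells whose closure contains $\sigma(r)$, and
which avoids $W_c$ for $c\notin J(r)$. Take a finite Lipschitz partition of unity
$(\psi_r)$ subordinate to these neighborhoods, and set
$w=\sum\psi_r\,w_{J(r),\sigma(r)}$. This Lipschitz map satisfies
\[w(\overline\sigma)\subset\overline\sigma,\qquad
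w(W_c\cap\overline\sigma)\subset A_c\cap\overline\sigma.\]
Choose $\tau>0$ with $\tau(1+\mathrm{Lip}(w))<1$. For $t\in[0,1]$, put
\[\Phi_t(z)=(1-t\tau)z+t\tau\,w(z).\]
This map is injective and sends every cell $\sigma$ into itself. The set
$\Phi_t(\sigma)$ is open in $\sigma$ by invariance of domain. It is closed in
$\sigma$ because the boundary is sent to the boundary. So $\Phi_t$ is a homeomorphism
preserving every cell.

By convexity, $\Phi_t(W_c)\subset W_c$ and $\Phi_t(U_c')\subset U_c'$. For
$z\in W_c$, the distance from $\Phi_1^q(z)$ to $A_c$ is at most
$(1-\tau)^q\,\mathrm{diam}\,\Delta$. Hence $\Phi_1^q(W_c)\subset U_c'$ for all $c$
when $q$ is large. Put $\Psi_t=\Phi_t^{-q}$. Then $(\Psi_t)_*$ is a homotopy starting
at the identity, both on $M_i(\mathbf W)$ and on $M_i(\mathbf U')$. Moreover $\Psi_1$
induces a map $M_i(\mathbf U')\to M_i(\mathbf W)$. This map is a homotopy inverse of
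$\mathrm{id}_*$.

\emph{Step 4: conclusion.} By \eqref{model} and Carath\'eodory's theorem, the compact
sets $M_i(\mathbf U')$ are defined by first-order formulas over $\R$, with
parameters, whose length is bounded in terms of $N$. In particular they are
polyhedra. By Step 3 and \eqref{limit}, the map $S_i\to M_i(\mathbf U')$ is a shape
equivalence, hence a homotopy equivalence. These maps are compatible with the
inclusions, so $\hoc S_i$ is homotopy equivalent to $\hoc M_i(\mathbf U')$. The latter
is again a compact semi-algebraic set defined by a formula of bounded length. Such
sets have finitely many topological types, by Hardt's theorem \cite[\S9.3]{BCR}.
\end{proof}

\section{The main theorem}\label{s-main}

We first bound the homotopy type in terms of the complexity of a tower. We then show
that the complexity is bounded in a family, and we finally glue.

\begin{theo}\label{bounded}
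For every integer $N$ there is a finite set $\mathscr F_N$ of polyhedra with the
following property. Let $K$ be a non-trivially valued analytic field, and let
$f_1,\dots,f_m\in T_n^\circ$ admit an adapted tower of complexity at most $N$. Let
$\II$ be an ordered set with at most $N$ elements, let $(J_i)_{i\in\II}$ be a
decreasing family of subsets of $\{1,\dots,m\}$, and let $Z_i\subset\D^n$ be the zero
locus of $(f_j)_{j\in J_i}$. Then $\hoc Z_i$ is homotopy equivalent to an element of
$\mathscr F_N$.
\end{theo}

\begin{proof}
For $\eps\in(0,1)$, put
\[Z_i^\eps=\{|f_j|\leq\eps\text{ for }j\in J_i\},\qquad
Z_i'=Z_i^\eps\cap\{|P_l|\geq\eps^{d_l}\text{ for all }l\}.\]
We claim that if $\eps$ is small, all the inclusions
\[Z_i\subset Z_i^\eps\supset Z_i'\supset Z_i'\cap\Upsilon\]
are homotopy equivalences. How small $\eps$ has to be does not matter.

For the first one, Theorem \ref{retract} lets us intersect both sides with
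$\Upsilon$. By Proposition \ref{semialg}, we are then comparing the zero set of a
non-negative continuous semi-algebraic function on a compact set with a small
sublevel set, which deformation retracts onto it \cite[\S9.3]{BCR}.

For the second one, we inflate all variables with radius $t\in[0,\eps]$. This changes
$|f_j|$ into a number at most $\max(|f_j|,t)$, and $|P_l|$ into a number at least
$\max(|P_l|,t^{d_l})$. So the homotopy preserves both sets, and sends $Z_i^\eps$ into
$Z_i'$ at time $\eps$.

The third inclusion is a homotopy equivalence by Theorem \ref{retract}. Now the
$Z_i'\cap\Upsilon$ are polyhedra by Proposition \ref{semialg}, and they are cellular
subsets of $\Upsilon|_\Delta$. Theorems \ref{charts} and \ref{finite} conclude the
proof, since their bounds do not depend on $\eps$.
\end{proof}

\begin{prop}\label{uniform}
Assume that $k$ is non-trivially valued, and let $f_1,\dots,f_m$ belong to
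$k^\circ\langle a_1,\dots,a_s,y_1,\dots,y_n\rangle$. There is an integer $N$ with the
following property. For every analytic extension $K$ of $k$ and every
$a\in(K^\circ)^s$, the non-zero functions among the $f_j(a,\cdot)$ admit, after a
change of coordinates, an adapted tower of complexity at most $N$.
\end{prop}

\begin{proof}
Otherwise, choose a counter-example $(K_\nu,a_\nu)$ for every value $N=\nu$. Let
$K^*$ be the ultraproduct of the $K_\nu$ along a non-principal ultrafilter.

We use the Lipshitz--Robinson rings of separated power series over $k^\circ$
\cite{LR}. They contain the rings of restricted power series and form a separated
Weierstrass system \cite[\S4.4]{CL}. Their elements have two kinds of variables, which
range over the valuation ring and over its maximal ideal. They can be evaluated in
every $K_\nu$, hence in $K^*$. Let $\mathscr A_n$ be the ring of functions on
$(K^{*\circ})^n$ obtained from such series by giving values in $K^*$ to all variables
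but $n$ of the first kind. It is a subring of the ultraproduct of the rings
$K_\nu^\circ\langle y_1,\dots,y_n\rangle$, and it contains the classes of the
sequences $(f_j(a_\nu,\cdot))_\nu$.

By \cite[Thm.~4.5.7]{CL}, the $\mathscr A_n$ are part of a Weierstrass system over
$K^{*\circ}$. We need the following properties of such a system
\cite[\S4.1, Thm.~4.2.15 and Prop.~4.5.3]{CL}.
\begin{enumerate}
\item[(a)] The rings $\mathscr A_n$ are stable under polynomial substitutions with
coefficients in $K^{*\circ}$.
\item[(b)] Weierstrass preparation and division hold for every element which is
congruent modulo $K^{*\circ\circ}\mathscr A_n$ to a polynomial that is monic in one
of the variables.
\item[(c)] Every element of $\mathscr A_n$ is a \emph{finite} sum
$\sum c_Iy^I(1+g_I)$, with $c_I\in K^{*\circ}$ and
$g_I\in K^{*\circ\circ}\mathscr A_n$.
\end{enumerate}

By (c), a non-zero element is a constant times an element whose reduction is a
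non-zero polynomial. So (a) and (b) let us carry out the construction of
\ref{ss-exist} with $P_i\in\mathscr A_{i-1}[y_i]$. Dividing successively by
$P_n-\xi_n,\dots,P_1-\xi_1$ in $\mathscr A_{2n}$, we see that the coordinates of any
element of $\mathscr A_n$ in the basis $(y^I)_{I_i<d_i}$ are elements of
$\mathscr A_n$ in the variables $\xi$. The same then holds for the coefficients $q_e$
of $Q$.

For almost all $\nu$, these data specialize to an adapted tower over $K_\nu$ whose
degrees do not depend on $\nu$. The dominant exponents of its coefficients $q_e$ lie
in the finite sets given by (c). So its complexity is bounded independently of $\nu$,
a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We may assume that $X$ is affinoid. A pair $(x,L)$ is a morphism $\mathscr M(L)\to X$.
We denote base change along it by the subscript $L$.

\subsubsection{Choice of a covering}
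There is an increasing family $(V_i)_{i\in\II}$ of affinoid domains of $Y$, indexed by
a finite ordered set, such that $\{i:y\in V_i\}$ has a least element for every
$y\in Y$.

If $Y$ is good, choose affinoid domains $Y_1,\dots,Y_m$ whose interiors cover $Y$.
Take them small enough that those through any given point lie in a common affinoid
domain. All their intersections are then affinoid. We take for $\II$ the set of
non-empty subsets of $\{1,\dots,m\}$, ordered by reverse inclusion, and for $V_i$ the
corresponding intersections.

In general it suffices to find a finite affinoid covering in which the intersection
of two members is a union of members, and to order it by inclusion. Start from any
finite affinoid covering $Y_1,\dots,Y_m$, and suppose this achieved for
$Y_1\cup\dots\cup Y_{m-1}$. Write the intersection of each member with $Y_m$ as a
finite union of affinoid domains. Add these domains, $Y_m$ itself, and all their
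intersections, which are affinoid because they are taken inside $Y_m$.

\subsubsection{The homotopy colimit}
We show that the spaces $\hoc V_{i,L}$ are homotopy equivalent to polyhedra from a
finite set. Choose a $k$-free polyradius $R$ such that $k_R$ is non-trivially valued
and such that $X$ and the $V_i$ become strict over it. By Lemma \ref{proj}, we may
replace $L$ with its extension $\hr{\eta_R}$, which contains $k_R$. So we may assume
that $k$ is non-trivially valued and that $X$ and the $V_i$ are strictly affinoid.

Choose closed immersions $V_i\hookrightarrow X\times\D^{n_i}$. The map
$V_i\to X\times\prod_{i'\geq i}\D^{n_{i'}}$ is also a closed immersion. Put
$n=\sum n_i$ and
\[Z_i=V_i\times\prod_{i'\not\geq i}\D^{n_{i'}}\subset X\times\D^n.\]
The $Z_i$ form an increasing family of Zariski-closed subsets. The projections
$Z_i\to V_i$ are compatible with the inclusions, and $Z_{i,L}\to V_{i,L}$ is a
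homotopy equivalence by Lemma \ref{proj}.

Embed $X$ in some $\D^s$, and lift equations of the $Z_i$ to
$k^\circ\langle a,y\rangle$. We include those of $Z_{i'}$ among those of $Z_i$
whenever $i\leq i'$. Proposition \ref{uniform} and Theorem \ref{bounded} then give
the required finite set $\mathscr F$.

\subsubsection{Comparison with the fiber}
We return to the original field $L$. It remains to study the projection
$\hoc V_{i,L}\to Y_L$. For a downward closed subset $\JJ$ of $\II$, let $Y_\JJ$ be
the union and $\widetilde Y_\JJ$ the homotopy colimit of the $V_{i,L}$ with
$i\in\JJ$. Both constructions commute with unions and intersections of such subsets.

Let $\Sigma$ be a polyhedron. We show by induction on $|\JJ|$ that
$\mathrm{Map}(Y_\JJ,\Sigma)\to\mathrm{Map}(\widetilde Y_\JJ,\Sigma)$ is a weak
equivalence. If $\JJ$ is empty or has a greatest element,
$\widetilde Y_\JJ\to Y_\JJ$ is a homotopy equivalence. Otherwise $\JJ$ is the union
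of two smaller downward closed subsets. By Borsuk's homotopy extension theorem,
restriction to a closed subset of a compact space induces a Serre fibration on
$\mathrm{Map}(-,\Sigma)$. So the two mapping spaces are homotopy fiber products of
the smaller ones, and the induction goes through. For $\JJ=\II$ we find that the
projection is a shape equivalence. A homotopy equivalence from $\hoc V_{i,L}$ to an
element of $\mathscr F$ therefore factors, up to homotopy, through a shape
equivalence defined on $Y_L$. This proves (1).

Assume that $\phi$ is good. Then $\hoc V_{i,L}$ is the set of pairs $(t,y)$, with $t$
in the simplex on $\{1,\dots,m\}$, such that $y\in Y_{a,L}$ whenever $t_a>0$. A
partition of unity gives a section of the projection. The fibers are convex, so the
projection is a homotopy equivalence.

Assume finally that $L$ has a countable dense subfield. By Corollary \ref{anr}, the
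sum theorem \cite[Ch.~IV, \S6]{Bor} and the same induction on $\JJ$, the space $Y_L$
is a compact metrizable absolute neighborhood retract. It is thus a homotopy retract
of a polyhedron, and the shape equivalence is a homotopy equivalence by \ref{ss-top}.
This proves (2). \qed

\subsection{Proof of Corollary \ref{laurent}}
Let $Z$ be the affinoid space. We may assume that all radii are at most some number
$R$ exceeding the spectral norms of the given functions. Let $X$ be the polydisc of
radius $R$ with coordinates $t_j,t_l'$. Define $Y\subset X\times Z\times\D^{a+b}$ by
the equations $f_j=t_jz_j$ and $g_lz_l'=t_l'$. The fiber of $Y$ at $\eta_{(r,s)}$ is
the domain under study, extended to $\hr{\eta_{(r,s)}}$. We conclude by Lemma
\ref{proj} and Theorem \ref{main}. \qed

\section{The homotopy type is not a subanalytic function}

We show here that Theorem \ref{main} cannot come from a constructibility statement on
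the target. Let $k$ be algebraically closed of characteristic $p>0$, and let
$\varpi\in k$ satisfy $0<|\varpi|<1$. A set is \emph{subanalytic} if it is definable
in the valued field $k$ expanded by all separated power series. This structure has
quantifier elimination in the language with division, see \cite{Lip} and
\cite[\S4.5]{CL}.

Let $\mathsf M$ be the set of positive squares. Let $Y\subset\D^4$ be defined by
\[z^p-c^{p-1}z=xt+\sum_{m\in\mathsf M}(\varpi t)^{p^{m+1}},\]
and map it to $\D^2$ by $(x,c)$.

\begin{prop}\label{counter}
The set $\Xi$ of pairs $(x,c)\in(k^\circ)^2$ whose fiber is disconnected is not
subanalytic.
\end{prop}

\begin{proof}
Let $c\neq0$, and put $u=x/c^p$, $w=z/c$ and $\lambda_m=\varpi c^{-p^{-m}}$. The fiber
is the Artin--Schreier cover
\[w^p-w=ut+\sum_{m\in\mathsf M}(\lambda_mt)^{p^{m+1}}\]
of the unit disc. Modulo the elements $g^p-g$ with $g\in k\langle t\rangle$, we may
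drop the terms of norm less than $1$ and replace each remaining
$(\lambda_mt)^{p^{m+1}}$ with $\lambda_mt$. Moreover $\lambda t$ has the form $g^p-g$
if and only if $|\lambda|<1$. Hence
\begin{equation}\label{ball}
(x,c)\in\Xi\iff\Bigl|u+\sum_{|\lambda_m|\geq1}\lambda_m\Bigr|<1,
\end{equation}
where the sum is finite. In particular, every $c\neq0$ occurs in $\Xi$.

Suppose that $\Xi$ is subanalytic. In a non-principal ultrapower of $k$, let $c$ be
the class of a sequence of non-zero elements tending to zero. The substructure
generated by $k$ and $c$ consists of values at $c$ of germs of meromorphic functions
at the origin. Its algebraic closure is again a substructure
\cite[Thm.~4.5.11]{CL}, and it is elementary by quantifier elimination. So it
contains some $x$ with $(x,c)\in\Xi$. Being algebraic, $u=x/c^p$ satisfies an
equation
\[\sum_{j=0}^db_j(c)u^{p^j}=0,\]
where the $b_j$ are germs of analytic functions and $b_{j_0}(0)\neq0$ for some $j_0$.

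Choose $m_0>d$ in $\mathsf M$ at distance more than $d$ from all other elements of
$\mathsf M$. Let $m_1$ be the next element, and put
$u_0=\sum_{m\in\mathsf M,\,m\leq m_0}\lambda_m$. By \eqref{ball}, we have
$|u+u_0|\leq|c|^{-p^{-m_1}}$. Therefore the Puiseux series
$b=\sum b_j(c)u_0^{p^j}$ satisfies $|b|\leq C|c|^{-p^{d-m_1}}$ for some real constant
$C$.

The exponents of $b$ have the form $e-p^{j-m}$ with $e\in\Z_{\geq0}$. By the choice
of $m_0$, the exponent $-p^{j_0-m_0}$ arises only once, with the non-zero coefficient
$b_{j_0}(0)\varpi^{p^{j_0}}$. So $|b|\geq C'|c|^{-p^{-m_0}}$ for some real $C'>0$.
Since $|c|$ is infinitesimal and $m_1-d>m_0$, the two bounds are incompatible.
\end{proof}

\end{document}
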